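# Perfectly Secure Oblivious RAM with O(log² N) Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an oblivious RAM for N words that never errs and whose access pattern has exactly the same distribution for all request sequences of a given length. It has expected amortized overhead O(log² N), with O(N) words on the server and O(1) words on the client. The best previous bound for perfect security was O(log³ N / log log N). Our bound matches the best known one for statistical security. For blocks of Ω(log² N) bits we obtain the optimal bandwidth overhead O(log N).

## 1. Introduction

### Model

Words have Θ(log N) bits. A client with O(1) private words serves an online sequence of reads and writes to a logical memory of N words, using a passive server. The *cost* is the number of server words probed.

The *trace* is the sequence of probed addresses and probe types, with request boundaries marked. As usual, stored contents and local computation are not part of the trace. The client may draw uniform integers from ranges of size N^{O(1)}. With fair coins, this can be done by rejection sampling without any probe.

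An oblivious RAM (ORAM) is *perfect* if it always answers correctly and any two request sequences of equal length give identically distributed traces.

### Previous results

ORAM was introduced by Goldreich and Ostrovsky [GO96]. The following bounds were known for word-size blocks.

| Security | Overhead | Source |
|---|---|---|
| Perfect | O(log³ N) | Damgård, Meldgaard, Nielsen [DMN11] |
| Perfect, linear space | O(log³ N) | Chan, Nayak, Shi [CNS18] |
| Perfect | O(log³ N / log log N) | Chan, Shi, Lin, Nayak [CSLN21] |
| Statistical | O(log² N) | Stefanov et al. [S+13]; Chan, Shi [CS17] |
| Computational | O(log N) | Asharov et al. [A+20] |
| Lower bound for all three | Ω(log N) | Larsen, Nielsen [LN18] |

Thus the best perfect construction was almost a logarithmic factor slower than the best statistical one. Thießen and Vahrenhold [TV24] closed the corresponding gap for *offline* ORAM, where addresses are known in advance. We close it for ordinary online ORAM.

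### New results

**Theorem 1.** There is a perfect ORAM with O(N) server words and O(1) client words that serves any t requests at expected cost O(N log N + t log² N), including initialization.

**Theorem 2.** For N blocks of B ≤ N^{O(1)} words each, there is a perfect ORAM with O(NB) server words, O(1) client words, and expected amortized cost O(B log N + log² N).

For B ≥ log N, Theorem 2 transfers O(log N) bits per requested bit, which is optimal by [LN18].

Our bounds are expected and amortized; the bound of [CSLN21] can also be made deterministic. For word-size blocks, the gap between log N and log² N remains open, as it does for statistical security.

### Ideas and credit

The starting point is the succinct ORAM of Onodera and Shibuya [OS18]. They make buckets polylogarithmically large and fill them using two choices, so that a bucket exceeds its mean load by only a vanishing fraction. They use this to save space. We use it to save *pointer updates*.

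Earlier perfect ORAMs with polylogarithmic overhead sort whenever they merge shuffled arrays, because every pointer must learn its target's new position. Section 3 uses large buckets and two-choice balancing to realize an exactly uniform merge in which all but an O(1/log N) fraction of positions follow short, precomputed routes. A word-size pointer can then carry all its future routes, and only the excess needs sorting. The two choices come from an expander, so the bound on the excess holds with certainty.

Section 4 builds from this a store for read-once nodes. It costs O(log N) per node, but reveals a coarse age class for each read. Section 5 gives a search structure that reads O(log log N) nodes from each of O(log N / log log N) classes, so revealing classes is harmless.

We also use hierarchical rebuilding [GO96, KLO12], pointers into shuffled arrays [CNS18], interspersing [PPRY18, A+20], the single-access abstraction [AHR24], balancing along matchings [RSW98], and the idea of fractional cascading [CG86].

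## 2. Tools

Logarithms are binary, [n] = {0,…,n−1}, and ν(x) is the exponent of 2 in x. Assume N is a sufficiently large power of two, and put L = log N.

Records have O(1) words unless stated otherwise. Lists are padded with blanks to public lengths. A *fixed trace* is one that depends only on public parameters.

We use four published results. The three algorithms have fixed traces, linear space, and O(1) client words.

- **Sorting [AKS83].** One can sort n records at cost O(n log n). Hence two lists can be joined on a key by O(1) sorts and scans.
- **Compaction [A+20].** One can move the marked records of an n-record array to the front at cost O(n). Records are treated as indivisible, and the permutation depends only on the marks. It can be undone at the same cost by replaying its moves backwards. For B-word records the cost is O(nB).
- **Offline ORAM [TV24].** Given in advance a secret sequence of n addresses in a memory of size O(n), one can serve the accesses at total cost O(n log n). The values written may be supplied online.
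- **Expanders (Margulis, Gabber–Galil; see [HLW06, §8]).** For every n = 2·4^e with e ≥ 1, there are eight perfect matchings on [n], computable with O(1) arithmetic operations, whose union has second eigenvalue at most 5√2 < 8. This is the bipartite double cover of the Gabber–Galil graph.

A uniform subset of a given secret size can be marked in one scan: mark each candidate with probability (number still needed)/(number of candidates left).

To *shuffle* O(N) records, sort them by independent keys from [N³], retrying after a tie. The result is exactly uniform and independent of the number of retries.

To *intersperse* two independently shuffled arrays of lengths n₁ and n₂, mark a uniform n₁-subset of [n₁+n₂], compact the marks, and undo that compaction on the concatenated arrays. The result is uniformly shuffled, and the cost is linear.

**Lemma 3 (batch access).** Given q ≥ 1 secret positions in an array of length n, where n,q = O(N), one can read those records or overwrite specified fields in them at cost O(n+qL), with a fixed trace.

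*Proof.* Cut the array into groups of L positions. Sort the requests together with one header per group. In one scan, compute for each header an L-bit mask of the requested positions in its group. Sort the headers back. This costs O(n+qL).

Use the masks to mark the array, and compact it. Join its first min(q,n) records with the requests, then undo the compaction. ∎

## 3. Exact mixing by two choices

**Lemma 4.** Let m and χ be powers of two with χ ≤ √L and M = χm = O(N). Call the elements of [χ]×[m] *slots*. At cost O(M log L), with a fixed trace, one can sample a bijection ρ from the slots to [M] and a permutation π of the slots such that:

1. The sets ρπ({c}×[m]), for c ∈ [χ], form a uniformly random ordered partition of [M] into sets of size m.
2. In every outcome, π moves only O(M/L) slots. It is output as a list of moves.
3. Each slot s has a code of O(log L) bits. From s and its code, the client can compute ρ(s) without probes.
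4. Records carrying their codes can be permuted by ρ at cost O(M log L), with a fixed trace.

The sampler can also carry a given record from each position ρ(s) to slot s.

*Proof.* Regard the positions in [M] as balls. Colour them uniformly subject to having m balls of each of χ colours. This takes log χ rounds of interspersing, starting from monochromatic arrays.

If M < 16L², use a single bucket of size Z = M and skip the balancing below. Otherwise choose a power of two Z ∈ [L²,4L²) such that n = M/Z has the form 2·4^e. Ball y starts in bucket ⌊y/Z⌋.

*Balancing.* A round pairs the buckets by one expander matching and redistributes the 2Z balls of each pair. Each ball goes to whichever of the two buckets has so far received fewer balls of its colour in this round.

Within a pair, all ties for a given colour are broken the same way. The number of colours with an odd count is even, and we break ties towards each bucket for half of these colours. Both buckets therefore receive exactly Z balls, and each colour count is within 1/2 of the pair's average.

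Two scans with χ-bit masks compute these choices, and compaction moves the balls. A round costs O(M). A *sweep* consists of one round for each of the eight matchings.

*Convergence.* Let A_l be the orthogonal projection that averages a vector along matching l. Put γ = (8−5√2)/2. For x₀ with coordinate sum zero, the spectral gap gives

$$\sum_{l=1}^8\|x_0-A_lx_0\|^2\ge\gamma\|x_0\|^2.$$

Put x_l = A_l x_{l−1} and

$$\Delta=\|x_0\|^2-\|x_8\|^2=\sum_{l=1}^8\|x_l-x_{l-1}\|^2.$$

Since x_l lies in the range of A_l, we have ‖x₀−A_l x₀‖² ≤ ‖x₀−x_l‖² ≤ 8Δ. Hence Δ ≥ γ‖x₀‖²/64. An exact sweep therefore contracts norms by an absolute constant θ < 1.

Fix a colour, and let x be its vector of bucket loads minus Z/χ. Initially ‖x‖ ≤ Z√n. Rounding adds a vector of norm at most √n/2 in each round, so an actual sweep gives

$$\|x'\|\le\theta\|x\|+4\sqrt n.$$

After O(log Z) = O(log L) sweeps, ‖x‖ = O(√n), and hence ‖x‖₁ = O(n). This holds for every colouring.

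*The maps.* Give slot (c,x) colour c and assign it to bucket ⌊xχ/Z⌋. Each bucket has Z/χ slots of every colour. In each bucket, assign balls bijectively to slots, matching colours whenever possible. This takes O(1) sorts per bucket. Let ρ(s) be the ball assigned to s.

The number of mismatches is O(χn) = O(M/L), and is zero in the single-bucket case. Each colour has equally many mismatched slots and mismatched balls. Let π fix the matched slots and send the mismatched slots of colour c bijectively to the slots holding mismatched balls of colour c. Compaction followed by sorting the mismatches computes π at cost O(M).

Now ρπ({c}×[m]) is exactly colour class c. This proves (1) and (2).

The code of s records, for each round, whether ball ρ(s) changed bucket. It also records the ball's original offset in its bucket. This proves (3).

For (4), undo the rounds using these bits and one compaction per pair, then sort each bucket by offset. The last assertion follows by attaching the given records to the balls. ∎

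## 4. A store for read-once nodes

### Parameters and interface

Set

$$k=\lfloor(\log L)/4\rfloor,\qquad H=L-\lceil\log L\rceil,\qquad T=2^H=\Theta(N/L).$$

An *epoch* has steps t = 1,…,T. Choose 0 = h₀ < h₁ < … < h_S = H with consecutive differences between k and 2k. Thus S = O(L/k). For i < S define

$$\chi_i=2^{h_{i+1}-h_i}\le\sqrt L,\qquad P_i=2^{h_{i+1}},$$

and put P_S = T.

A *node* has O(1) words, including at most four pointers. It has a *class* in {0,…,S} and is either *temporary* or *lasting*. Exactly one pointer leads to each live node. That pointer is in another node or is *external*, meaning held by the caller.

The store starts each epoch empty and supports three operations.

- **take(i,p).** Here p is null or an external pointer to a class-i node. Delete and return that node, if any. Its pointers become external.
- **put(i,batch).** Create a batch of class-i nodes, all temporary or all lasting. They may point to one another, and may absorb external pointers to nodes of class at least i. Return pointers to the *roots*, the new nodes not pointed to within the batch.
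- **promote(i),** for i ≤ S−2. Move all class-i nodes to class i+1. The caller supplies a list containing all external pointers, which the store updates.

The calls to promote(i) divide the epoch into *periods* of class i. A caller is *admissible* if it satisfies the following conditions. Batch sizes are counted with padding.

**(A1)** The caller is deterministic. It learns from a pointer only its class and whether it is null. The sequence of calls, including classes, list lengths and batch types, is fixed in advance.

**(A2)** It calls promote(i) exactly in the steps t < T divisible by P_i, once in each. At that time all lower classes are empty and class i has no temporary nodes.

**(A3)** Lasting nodes are put in class 0 only before the step's promotions, and there are O(L) of them per step. For 0 < i < S, they are put in class i only after promote(i−1) in the same step and before any promote(i) in that step, and there are O(kP_i) of them per period. None are put in class S.

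**(A4)** In each period of class i, each of the following is O(kP_i):

- the number of takes;
- the number of roots of lasting batches;
- the total length of the lists given to promote(i−1) and promote(i);
- the number of temporary nodes created, except that O(N) is allowed for i = S.

**Proposition 5.** For an admissible caller, the store can be implemented without error in O(N) space, with a trace distribution independent of the caller's input. A class-i put of length q has expected cost O(L·2^{h_i}+qL). All other work has expected cost O(TL²) per epoch.

The rest of this section proves the proposition.

### Layout and pointers

Let m_i = Λ·2^{h_i}, where Λ = Θ(L) is a power of two with a sufficiently large constant. Every class i has one temporary array of m_i slots. For i < S it also has χ_i lasting arrays of that size. The total size is O(ΛT) = O(N).

The c-th lasting array of class 0 receives the lasting nodes of the c-th step of the period. For i > 0, the c-th lasting array is produced by the c-th call to promote(i−1) in the period, and receives the lasting puts that follow that call.

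A position from which a node was taken is *spent* for the rest of the period. Write X_c for the set of spent positions in array c. Let Q_i = Θ(kP_i) bound the number of takes per period. Since k√L = o(L), we have Q_i ≤ m_i/16.

A lasting array of class i receives only nodes created within its own block of 2^{h_i} steps. By (A3), their number is

$$O(L2^{h_i}+Sk2^{h_i}+kP_i)=O(L2^{h_i}).$$

By (A4), a temporary array obeys the same bound. For large enough Λ, no array receives more than m_i/2 nodes, so puts always have room.

At the start of the epoch, sample an independent pair (ρ,π) from Lemma 4 for each period of each class i ≤ S−2. Use χ = χ_i and m = m_i, so that M = m_{i+1}.

Following the successive maps ρ from a slot of a lasting array gives one slot in each later class up to S−1. The *name* of a slot consists of its class, array number and position, followed by the codes along this route. Temporary slots need no codes. A name has O(L+S log L) = O(L) bits. From the name of s, the client can compute the name of ρ(s).

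Every slot stores its own name. **A pointer to a node is the name of its slot.**

Compute the names from class S−1 down to class 0, carrying codes backwards through the sampler. Over the epoch, each class has ΛT lasting slots. The cost is therefore O(SΛT log L) = O(TL²). Retain only the class-0 names and the lists describing the maps π. These occupy O(ΛT+ST) = O(N) words.

Each node also has a back pointer, intended to identify the field that points to it. A pointer carries a flag, *linked*, which guarantees that its target's back pointer is correct. External pointers are unlinked.

### Put

In the appropriate array, mark a uniform q-subset of the empty, unspent slots. Extract their names by compaction, shuffle them, and assign them to the batch entries. Blank entries leave their slots empty.

Use joins to fill in the pointers within the batch and their back pointers, and flag those pointers linked. Write the nodes using Lemma 3. The expected cost is O(m_i+qL).

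### Take

Write m = m_i and Q = Q_i. *Column z* consists of position z in every array of the class. For each period, keep a bitmap V of probed columns and a log, both initially empty.

A take performs *trials*, numbered τ = 0,1,… throughout the period. Independent uniform values r₀,…,r_{4Q−1} ∈ [m] are drawn in advance. Trial τ proceeds as follows.

1. Read log entry min(r_τ,4Q). Entry 4Q is always blank.
2. Choose a column z.
   - If the pointer is null or its target has already been fetched, choose z uniformly.
   - Otherwise let the target be at position x of array c. If the log entry has the form (c,y), set z = y. If not, set z = x.
3. Read and rewrite column z. If this fetches the target, erase it, mark its position spent, and write (c,x) in log entry τ. Otherwise write a blank there.
4. If z ∉ V, add z to V and finish the take. Otherwise perform another trial.

Every logged position belongs to V, so a take cannot finish before fetching its target.

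All log addresses are known in advance. We keep the log in the offline ORAM, at cost O(QL) per period. If all 4Q trials are used up, any unfinished take and all later takes of the period scan the entire class instead.

### Promote

Put M = m_{i+1} = O(LP_i).

**Step 1: link.** Every pointer to a class-i node is external or lies in a class-i node. Indeed, lower classes are empty, and pointers never lead to a lower class.

Only O(kP_i) of these pointers are unlinked. To see this, consider the target of an unlinked pointer. Either it entered the class as a batch root, or it had an external pointer when it was promoted into the class, or the node that pointed to it on entry has since been taken. Condition (A4) bounds all three cases.

Extract the unlinked pointers into class i by compaction, and set their targets' back pointers by Lemma 3. Flag the pointers between class-i nodes linked. During this promotion, back pointers may also refer to entries of the external list.

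We can now relocate the contents of any q slots at cost O(M+qL), using O(1) batch accesses. First read the moving nodes and their destination names. Next update the field pointing to each moving node and the back pointers of its class-i children. Finally reread the moving nodes, erase them, and write them at their destinations. Slot names stay in place.

**Step 2: restore uniformity.** In each lasting array c, mark a fresh uniform set Y_c with |Y_c| = |X_c|. Relocate the contents of Y_c∖X_c to X_c∖Y_c, pairing positions in increasing order. There are at most Q_i moves in total, and they are found by compaction and sorting.

**Step 3: handle the excess.** Relocate slot contents according to π. There are O(M/L) moves.

**Step 4: mix.** Apply ρ to all slots, with their names and contents. In one scan of these slots and the external list, replace each class-i name s by the name of ρ(s). The result is the new array of class i+1, with no spent positions. Reset class i.

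Every step preserves the meaning of all pointers and has a fixed trace. The total cost is O(M log L+kP_iL) = O(kP_iL).

### Security

Fix the caller's input. By (A1), this fixes which nodes exist, which array holds each, and which node each take requests.

A pair (ρ,π) affects no position or column before its promotion. For the analysis we may therefore draw it at that promotion. Likewise, we may draw r_τ at trial τ.

Let the *history* consist of all columns so far, all values r_τ used so far, and the positions of all nodes taken so far. It determines the logs and the spent sets.

**Invariant.** Given the history, the placements in different arrays are independent. The placement in array c is a uniform injection of its live nodes into [m]∖X_c.

A put clearly preserves the invariant.

Consider a trial whose target is still in array c. Each y ∈ X_c appears exactly once in the log as (c,y), so column y is chosen with probability 1/m. Each z ∉ X_c is chosen with probability

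$$\left(1-\frac{|X_c|}{m}\right)\frac1{m-|X_c|}=\frac1m.$$

Thus the column is exactly uniform given the history. This is also true when there is no target.

A trial that does not fetch the target reveals nothing about live positions. Fetching the target, by a trial or a full scan, conditions a uniform injection on one value. The remaining nodes are then uniform outside the enlarged spent set. So takes preserve the invariant.

After Step 2 of a promotion, the placement in array c is uniform into [m]∖Y_c, given Y_c. Averaging over Y_c, which is not part of the history, makes it uniform into [m].

Now fill the empty slots with distinct imaginary nodes in random order. Each array becomes an independent uniform permutation. Given ρπ, array c is mapped by a uniform bijection onto ρπ({c}×[m]). These sets form a uniform ordered partition by Lemma 4. The merged array is therefore a uniform permutation. Removing the imaginary nodes proves the invariant for promotions.

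It follows that every column is uniform and independent of all earlier columns. The trace is a fixed function of the columns and the shuffle retry counts, which are independent of the columns. Its distribution does not depend on the input.

### Cost

Always |V| ≤ Q, so a trial fails to finish its take with conditional probability at most Q/m ≤ 1/16. Using up all 4Q trials requires at least 3Q failures. This has probability at most

$$2^{4Q}(Q/m)^{3Q}\le Q\,2^{4-8Q}/m\le1/m.$$

In that event the scans cost O(Qm√L), so their expected cost is O(Q√L). The trials themselves cost O(QL).

Takes, resets and promotion thus cost O(kP_iL) per period in expectation. Summing over periods and classes gives O(SkTL) = O(TL²). This proves Proposition 5. ∎

## 5. An admissible search structure

For 0 ≤ j ≤ L, let cl(j) be the largest i with h_i ≤ j. Each class corresponds to O(k) consecutive *levels* j.

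For any interval I of integers in [1,L], counting multiples of each power of two gives

$$\sum_{j\in I}(1+\nu(j))=O(|I|+\log L).\tag{1}$$

### Items

An *item* occupies O(1) words. It has a level j and an interval of logical addresses, and is of one of three kinds.

- A **cell** holds one address and its value.
- A **page** points to a temporary node holding at most four items of level j+1. Their intervals partition the page's interval.
- A **run** points to a tree of lasting nodes. Each leaf holds one item, called an *element* of the run. The elements have levels greater than j, and their intervals partition the run's interval. Each element of level ℓ has a distinct *rank* in {4ℓ,…,4ℓ+3}. Ranks increase or decrease monotonically with address.

Empty runs are discarded. Between steps, a *root list* of level-0 items partitions [N]. Every address therefore has exactly one cell.

The tree of a level-j run has a prescribed shape. Let g = ⌈log(4L+4)⌉ = O(k). Partition the rank range [4(j+1),2^g) into maximal dyadic blocks. The block starting at x has length 2^{ν(x)}, and the lengths strictly increase.

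The tree has a linked *spine* with one node per block, in order. Each spine node also points to the binary trie of the ranks in its block. Subtrees containing no element are omitted. Each pointer is stored with the address interval below it.

Runs support two operations.

**Split at address a.** Take the nodes on the path to the element containing a. Return that element. Make two pruned copies of the path, without its leaf, to represent the elements on either side as two runs of level j.

Suppose the returned element has level j′. Its block starts at 4ℓ for some j < ℓ ≤ j′ and has length 2^{ν(ℓ)+2}. Both the block's position on the spine and the height of its trie are O(1+ν(ℓ)). Hence the number of nodes taken and created is

$$O\Big(\min\Big\{k,\ \sum_{j<\ell\le j'}(1+\nu(\ell))\Big\}\Big).\tag{2}$$

**Advance from level j−1 to level j.** The first block starts at 4j and has length 2^{ν(j)+2}. Take its spine node, the leftmost path of its trie down to the range [4j,4j+4), and the subtree of that range. This releases the at most four elements of level j.

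The subtries hanging off the path cover blocks of lengths 4,8,…,2^{ν(j)+1}. Prepend spine nodes for them to the rest of the old spine. This gives the required tree of a level-j run. The operation takes and creates O(1+ν(j)) nodes, and can be done in one descent with O(1) client words.

### The algorithm

Each step of an epoch serves one request.

**Access to address a.** Remove the item containing a from the root list. While the current item is a page or a run, take its node or split it, respectively. Continue with the item containing a, and set the other resulting items aside.

On reaching the cell, serve the request. Give the cell level 0 and return it to the root list, together with any level-0 items set aside.

On each side of a, the levels of the remaining items set aside are nondecreasing towards a. There are at most four per level on each side: three from a page and one piece of a run. Form them into two new level-0 runs, one per side, and add these to the root list.

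Put all new nodes in class 0 as one lasting batch. It has at most four roots.

**Rebuild after access t < T.** Let J = ν(t), and start with the root list.

- *Up stages j = 1,…,J.* The list consists of level-(j−1) items. If j = h_{i+1}, first call promote(i). Replace each page by the items in its node. Advance each run, adding its released elements to the list. Raise the level of each cell in the list to j. Put the new nodes in class cl(j) as a lasting batch.
- *Down stages j = J,…,1.* Sort the list by address and group it in fours. Put the groups in class cl(j) as a temporary batch. Replace the list by the resulting pages of level j−1.

The final list is the new root list.

An epoch begins with the N cells at level L and performs down stages L,…,1. After its T-th access, scan the store and the root list, sort out the N cells, and start a new epoch.

All these operations preserve the definitions of items, so every request is answered correctly. It remains to show that they fit a fixed, admissible schedule.

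### Three lemmas

**Lemma 6.** Whenever the list consists of level-j items, it has at most 16·2^j items.

*Proof.* Use induction on time. The initial list of N cells at level L satisfies the bound.

For j < L, consider the most recent down stage j+1. It produced at most 8·2^j pages of level j. At that moment no cell or run had level at most j, since nested items have greater levels than their containers. Since then, no level-j page has been created and at most 2^{j+1} accesses have occurred.

Each access adds at most one cell of level at most j.

Say that a run, nested or not, *crosses j* if it has level at most j and an element of level greater than j. Every level-j run crosses j. Advancing a run cannot increase the number of crossing runs.

By monotonicity of ranks, splitting a run increases this number only if the run has level at most j and the returned element has level greater than j. Levels strictly increase during a search, so this happens at most once per access. Counting its two new runs, an access adds at most three crossing runs.

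The list therefore has at most 8·2^j+(1+3)·2^{j+1} = 16·2^j items. ∎

**Lemma 7.** Before every access:

1. the node of a level-j page has class cl(j+1);
2. all nodes of a level-j run have class at most cl(j), and its leaves have class exactly cl(j);
3. no pointer leads from a node to a node of lower class.

Moreover, (A2) holds, and every node taken in up stage j has class cl(j).

*Proof.* Down stages establish (1) and respect (3). An access creates nodes only in class 0 and creates leaves only for level-0 runs, so it preserves (1)–(3).

At the start of up stage j, all items have level at least j−1. By (1), all page nodes have class at least cl(j). So a class promoted in this stage contains no temporary node.

Classes are promoted in increasing order, and none is refilled during the up stages. Thus lower classes are empty at each promotion. After the stage's promotion, if any, every class below cl(j) is empty. Also, up stage h_{i+1} occurs exactly when P_i divides t. This gives (A2).

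It follows that all nodes of level-(j−1) pages and runs now have class exactly cl(j). Advancing those runs establishes (2) at level j.

For items of level at least j, the promotion moves no page node or leaf, and raises no node above class cl(j). Promoting an entire class preserves (3), and so does putting nodes in class cl(j) when all lower classes are empty. ∎

**Lemma 8.** A search takes nodes in nondecreasing order of class, and takes O(k) nodes from each class.

*Proof.* The order follows from Lemma 7(3).

Let the items visited have levels 0 = j₀ < j₁ < …, and put j_{−1} = 0. Move s opens the item of level j_s and returns the item of level j_{s+1}. Bound (2) applies to each move, including a move that opens a page.

For s ≥ 1, the last node taken in move s−1 is a leaf or a page node, so it has class at least cl(j_{s−1}). By Lemma 7, move s can therefore take a class-i node only if

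$$\mathrm{cl}(j_{s-1})\le i\le\mathrm{cl}(j_{s+1}).$$

Among these moves, at most one has cl(j_s) < i, at most one has cl(j_s) > i, and at most one has cl(j_s) = i < cl(j_{s+1}). Each of these three takes O(k) nodes.

For all the others, cl(j_s) = cl(j_{s+1}) = i. Their ranges (j_s,j_{s+1}] are disjoint subsets of the O(k) levels of class i. By (1) and (2), they take O(k) nodes in total. ∎

### Proof of Theorem 1

*The schedule.* For a sufficiently large constant C, each access makes exactly Ck takes in class 0, then Ck in class 1, and so on. Unneeded takes use null pointers. Lemma 8 shows that the search always fits.

Write the O(Sk) = O(L) results to a scratch array. Constructing the new nodes and root list from this array is an O(L)-time computation on O(L) words. Simulate each of its memory accesses by a full scan, padding to a fixed running time. This has a fixed trace and costs O(L²). The resulting batch has length O(L).

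Pad each level-j list to the bound in Lemma 6. In up stage j, give every list entry the same number O(1+ν(j)) of takes and batch entries. Surplus blanks are removed from the list by sorting. The sequence of store calls and all of the caller's own probes are now fixed. This gives (A1), and Lemma 7 gives (A2).

*The remaining conditions.* For i < S, each stage j with cl(j) = i occurs O(P_i/2^j) times per period. It takes and creates O(2^j(1+ν(j))) nodes. By (1), these stages contribute O(kP_i) per period. For class 0 this is O(k√L) = O(L).

Searches contribute O(kP_i) takes per period in every class, and each access batch has O(1) roots. A list given to promote(i) has length O(P_i). Class S receives only the O(N) initial page nodes. Lasting puts occur at the times allowed by (A3). Thus (A3) and (A4) hold.

Proposition 5 now gives perfect security and O(N) space. Different epochs use independent randomness.

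*The cost.* Apart from the O(TL²) per epoch in Proposition 5, there are three costs.

- An access, including its put, costs O(L²).
- Stage j, including its put and sorts, costs O(L·2^j(1+ν(j))) and occurs once per 2^j accesses. By (1), all stages together cost O(L²) per access.
- Starting and ending an epoch costs O(NL) = O(TL²).

An epoch therefore has expected cost O(TL²). Serving t requests takes at most 1+t/T epochs, for a total of O(NL+tL²). ∎

## 6. Large blocks: proof of Theorem 2

Keep the B-word blocks in separate *tables*. In the structure of Section 5, let each cell hold its block's table and position.

A table is a uniformly shuffled array of blocks and dummies, all with distinct identifiers. It comes with a list of the positions of its designated dummies, in identifier order. Sorting only identifiers and positions produces this list.

The base table has N blocks and T designated dummies. It is initialized by one shuffle, at one-time expected cost O(NBL).

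For j < H, table D_j is present when bit j of the number of completed accesses in the epoch is 1. It has 2^j inherited occupants and 2^j fresh designated dummies, and it serves exactly 2^j accesses.

*Access.* Find the cell, then probe one position in every present table. In the block's own table, probe its position. In each other table, probe the dummy whose list index is the number of accesses that table has already served. Read that list entry in both cases, and mark all probed positions visited. The requested block, updated if necessary, forms a *carry* array of length one.

*Rebuild.* Let J = ν(t). For j = 0,…,J−1, compact the 2^j unvisited occupants of D_j, intersperse them with the carry, and discard D_j. The carry now has length 2^J.

If t < T, intersperse the carry with 2^J fresh shuffled dummies to form D_J. Only the dummies' identifiers need shuffling. Every block in D_J was requested in the last 2^J steps. Its cell was then given level 0, and no earlier rebuild since has reached level J. So its cell is in the list at the end of the current up stages. One join updates all these cells. The cost is O(2^J(B+L)).

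If t = T, intersperse the carry with the N unvisited occupants of the base table. The result has the N current blocks and T dummies, and becomes the new base. Renumber its dummies in identifier order, and update all cells by sorting. The cost is O(N(B+L)).

The amortized cost is O(L(B+L)), and the space is O(NB).

*Security.* Fix the request sequence. It determines which occupant is probed in each table, and no occupant is probed twice in one table. By induction, given all positions probed so far, the unvisited occupants are uniformly arranged in the unvisited positions, independently across tables. Probing preserves this property. Compaction preserves it because its permutation depends only on the marks, and interspersing produces a uniform arrangement.

Each probe is therefore uniform among its table's unvisited positions, whatever the requests are. The trace of the structure in Section 5 does not depend on cell values and uses independent randomness. Hence the joint trace has the same distribution for every request sequence. ∎
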